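\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{facts}[thm]{Facts}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand\rk{\operatorname{rk}}
\newcommand\trace{\operatorname{trace}}
\newcommand\grad{\operatorname{grad}}

\begin{document}

\title{Rank rigidity for manifolds without conjugate points and with nondegenerate Green bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the higher rank rigidity theorem to complete smooth Riemannian manifolds of finite volume without conjugate points whose Green bundles meet only in the parallel Jacobi fields. This condition and the rank condition are needed only almost everywhere in some open set of directions. The condition on the Green bundles is automatic in the absence of focal points, and so we also obtain a short proof of the theorems of Ballmann, Burns--Spatzier and Watkins in finite volume. The argument uses neither convexity nor a boundary at infinity.
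\end{abstract}

\section{Introduction}

The rank of a geodesic in a complete Riemannian manifold is the dimension of its space of parallel Jacobi fields, and the rank of the manifold is the smallest rank of a geodesic. The manifold has higher rank if this number is at least two. The basic examples are Riemannian products and symmetric spaces of rank at least two. A rank rigidity theorem gives conditions under which there are no others.

Building on \cite{BBE,BBS}, Ballmann \cite{Ba} and Burns and Spatzier \cite{BS} proved such a theorem for manifolds of finite volume and bounded nonpositive curvature. Eberlein and Heber \cite{EH} removed the lower curvature bound and weakened finite volume to a recurrence condition. Watkins \cite{Wa} then replaced nonpositive curvature by the absence of focal points. A version for Hadamard spaces with a geometric group action appeared recently \cite{Had}. Molina and Olmos \cite{MO} obtained rigidity with no curvature assumption for manifolds whose flats are closed. Some hypothesis is necessary, since Spatzier and Strake \cite{SS} found compact counterexamples of nonnegative curvature.

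After Watkins' theorem the natural problem is rank rigidity for manifolds without conjugate points. For the general question of extending rigidity theorems to this class see \cite[Section 7]{BM}. The tools of the known proofs are missing here. The flat strip theorem fails \cite{Bu}, the Green bundles need not be continuous \cite{BBB}, and the divergence of geodesic rays, on which the boundary at infinity is based, is not available in dimension greater than two \cite{BM}.

What does survive is Green's construction \cite{Gr} of stable and unstable Jacobi fields. A Jacobi field which is both stable and unstable is called central. Parallel Jacobi fields are always central, and we call a geodesic nondegenerate if it has no other central Jacobi fields. Without focal points every geodesic is nondegenerate.

Our aim is to solve the rank rigidity problem without conjugate points in the nondegenerate case. We will prove the following. \emph{Let $M$ be a complete Riemannian manifold of finite volume without conjugate points. Assume that almost every vector in some nonempty open subset of the unit tangent bundle is tangent to a nondegenerate geodesic of rank at least two. Then the universal covering space of $M$ is a Riemannian product or an irreducible symmetric space of noncompact type and rank at least two.} The metric is only assumed to be smooth. We need no bound on the curvature or on the stable Jacobi fields, and no continuity of the Green bundles. We do not know whether nondegeneracy can be dropped, so the problem with no hypothesis on the Green bundles is not settled here.

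We now describe the contents of the sections. In Section 2 we recall the Green bundles and draw two consequences of recurrence. One of them, Lemma \ref{section}, says that an invariant open set of directions containing a strongly recurrent vector has sections over arbitrarily large balls. It takes over the role of the boundary at infinity.

In Section 3 we differentiate the space of parallel Jacobi fields with respect to the direction of the geodesic. This associates an endomorphism $A_w$ with every parallel Jacobi field $w$. We derive the differential equations of $A_w$ and show that its eigenvalues are real on a dense set.

In Section 4 we build a first integral $f$ of the geodesic flow from the traces of the $A_w$. The main results are Propositions \ref{horizontal} and \ref{nonconstant}, which say that $f$ is invariant under parallel transport and is not constant on the tangent spheres.

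In Section 5 we prove the rigidity theorem, Theorem \ref{main}, in which finite volume is replaced by a recurrence condition. First integrals entered this subject in \cite{BBS}, and the idea of concluding by means of the holonomy theorem of Berger and Simons is due to Ballmann \cite{Ba}.

In Section 6 we deduce the statement above (Corollary \ref{volume}) and a decomposition theorem. We also show that one nondegenerate geodesic of minimal rank suffices if the Green bundles are continuous, and we give a formulation in terms of Lyapunov exponents.

\section{Preliminaries on Jacobi fields and recurrence}

Let $X$ be an $n$-dimensional, complete, simply connected, smooth Riemannian manifold without conjugate points, and let $I(X)$ be its isometry group. All geodesics of $X$ are minimizing, and the distance function $d$ is smooth off the diagonal. For $0 \neq v \in T_pX$ we denote by $\gamma_v$ the geodesic with initial velocity $v$, by $\varphi_t(v) = \gamma_v'(t)$ the geodesic flow, and by $\Pi_t$ the parallel transport along $\gamma_v$ from time $0$ to time $t$. We write
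\[
R(a,b,c,e) = \langle R(a,b)c,e\rangle, \qquad R_vY = R(Y,v)v,
\]
with the sign for which the Jacobi equation is $Y'' + R_{\gamma'}Y = 0$. Jacobi fields are not required to be perpendicular to the geodesic. A set of nonzero tangent vectors is \emph{saturated} if it is invariant under $I(X)$, the geodesic flow and multiplication by positive numbers.

The initial values of the parallel Jacobi fields along $\gamma_v$ form the subspace
\[
P(v) = \bigcap_{t \in \mathbb R} \ker\big(\Pi_t^{-1}R_{\varphi_t(v)}\Pi_t\big) \subset T_pX .
\]
We put $\rk(v) = \dim P(v)$ and $N(v) = P(v)^\perp$. Note that $v \in P(v)$, that $P$ and $N$ are parallel along $\gamma_v$, and that the image of $R_v$ lies in $N(v)$. The following lemma is well known \cite{BBE,Wa}.

\begin{lem}\label{smooth}
The function $\rk$ is upper semicontinuous. On an open set where it is constant, $P(v)$ depends smoothly on $v$.
\end{lem}

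\begin{proof}
The endomorphism $Q_T(v) = \int_{-T}^T \Pi_t^{-1}R_{\varphi_t(v)}^2\Pi_t\,dt$ is smooth in $v$, and its kernel decreases to $P(v)$ as $T \to \infty$. Given $v_0$, choose $T$ with $\ker Q_T(v_0) = P(v_0)$. For $v$ near $v_0$ we have $P(v) \subset \ker Q_T(v)$ and $\dim\ker Q_T(v) \leq \rk(v_0)$. Both statements follow.
\end{proof}

Fix $0 \neq v \in T_pX$. For $T \neq 0$ and $y \in T_pX$ let $Y_T$ be the Jacobi field along $\gamma_v$ with $Y_T(0) = y$ and $Y_T(T) = 0$, and define $S_Ty = Y_T'(0)$.

\begin{facts}[see \cite{Gr,Eb}]\label{green}
\leavevmode
\begin{enumerate}[\upshape (a)]
\item $S_T$ is symmetric and $\frac{d}{dT}\langle S_Ty,y\rangle = |Y_T'(T)|^2$.
\item The limits $S^{\pm} = \lim_{T \to \pm\infty}S_T$ exist, and $S^- - S^+$ is positive semidefinite.
\item Call a Jacobi field $J$ stable if $J'(0) = S^+J(0)$, and unstable if $J'(0) = S^-J(0)$. These notions do not depend on the choice of the origin on $\gamma_v$.
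\end{enumerate}
\end{facts}

The formula in (a) is obtained by evaluating the Wronskian of $\partial_TY_T$ and $Y_T$ at the times $0$ and $T$. If $y \in N(v)$, then $Y_T$ has values in $N$. If $y \in P(v)$, then $S_Ty = -y/T$. Hence $S^\pm$ preserve $N(v)$ and vanish on $P(v)$.

\begin{defin}
The vector $v$ is \emph{nondegenerate} if $\ker(S^- - S^+) = P(v)$, that is, if every central Jacobi field along $\gamma_v$ is parallel.

For an open neighborhood $O$ of $v$, the \emph{return times} to $O$ are the numbers $t$ with $\varphi_t(v) \in I(X)\cdot O$. The vector $v$ is \emph{strongly recurrent} if, for every $O$, the return times have positive lower density in $(0,\infty)$ and in $(-\infty,0)$.

We call $v$ \emph{good} if it is nondegenerate and strongly recurrent.
\end{defin}

The set of good vectors is saturated.

\begin{rem}\label{birkhoff}
If $X$ covers a manifold $M$ of finite volume, then almost every vector is strongly recurrent, even with $I(X)$ replaced by the group of deck transformations. In fact, by Birkhoff's ergodic theorem, almost every point of an open subset of the unit tangent bundle $SM$ returns to that subset with positive frequency in both time directions. One applies this to a countable base of the topology.
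\end{rem}

\begin{lem}\label{bounded}
Let $v$ be strongly recurrent and let $O$ be an open neighborhood of $v$.
\begin{enumerate}[\upshape (i)]
\item There are return times $T_j \to +\infty$, and also return times $T_j \to -\infty$, such that $|T_j|\,|Y_{T_j}'(T_j)|^2 \to 0$ for all $y \in T_pX$.
\item A Jacobi field along $\gamma_v$ which is bounded on the positive (negative) return times is stable (unstable). In particular, if $v$ is good, a Jacobi field which is bounded on all return times is parallel.
\end{enumerate}
\end{lem}

\begin{proof}
We treat positive times, the other case being the same. Let $a(T)$ be the sum of $|Y_T'(T)|^2$ as $y$ runs through a basis. By Facts \ref{green} we have $\int_1^\infty a(T)\,dT < \infty$. The integral of $1/T$ over a set of positive lower density diverges. Therefore $Ta(T)$ is not bounded away from zero on the large return times, which proves (i).

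For a Jacobi field $J$, the constancy of the Wronskian gives
\[
\langle J'(0) - S_TJ(0),y\rangle = -\langle J(T),Y_T'(T)\rangle .
\]
We put $T = T_j$ and pass to the limit to obtain (ii).
\end{proof}

Without focal points, the angle under which a fixed ball is seen from far away is controlled by the monotonicity of distance functions (compare \cite[Section 2]{Wa}). The next proof uses an integral estimate in its place.

\begin{lem}\label{section}
Let $U$ be an open saturated set which contains a strongly recurrent vector, and let $\mathcal B \subset X$ be a closed metric ball. Then there is a smooth vector field $\xi$ near $\mathcal B$ such that $\xi(q) \in U$ for all $q \in \mathcal B$.
\end{lem}

\begin{proof}
Let $v \in U$ be a strongly recurrent unit vector and let $O$ be an open neighborhood of $v$ with compact closure in $U$. Put $\gamma = \gamma_v$ and $o_t = \gamma(-t)$. Let $\mathcal B'$ be a closed ball containing all geodesic segments with endpoints in $\mathcal B$, and choose $t_0 > 0$ such that $d(o_t,\mathcal B') \geq 3$ for $t \geq t_0$. The set $\mathcal T$ of all $t \geq t_0$ for which $-t$ is a return time has infinite measure. By compactness there is $\delta > 0$ such that, for $t \in \mathcal T$, every $e \in T_{o_t}X$ with $|e - \gamma'(-t)| < \delta$ belongs to $U$.

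For $q \in \mathcal B'$ and $t \geq t_0$ let $e_t(q) \in T_{o_t}X$ be the unit vector pointing to $q$. The first variation formula gives
\[
\frac{d}{dt}\big(d(o_t,q) - t\big) = \langle e_t(q),\gamma'(-t)\rangle - 1 = -\tfrac12|e_t(q) - \gamma'(-t)|^2 .
\]
Since $d(o_t,q) - t \geq -d(\gamma(0),q)$, it follows that
\begin{equation}\label{angle}
\int_{t_0}^\infty |e_t(q) - \gamma'(-t)|^2\,dt < \infty .
\end{equation}

We claim that the maps $e_t$, $t \in \mathcal T$, have a common Lipschitz constant $L > 0$ on $\mathcal B$. Let $q \in \mathcal B'$ and let $\sigma$ be the unit speed geodesic with $\sigma(0) = o_t$ and $\sigma(\ell) = q$, where $\ell \geq 3$. For all $x,x' \in X$ we have
\begin{align*}
d(x,x') &\leq \ell - 2 + d(x,\sigma(1)) + d(x',\sigma(\ell-1)),\\
d(x,x') &\geq \ell + 2 - d(x,\sigma(-1)) - d(x',\sigma(\ell+1)),
\end{align*}
with equality at $(x,x') = (o_t,q)$. So the Hessian of $d$ on $X \times X$ at this point lies between the Hessians of the two right hand sides. These involve only distance functions from points at distance one from $o_t$ or $q$. They are uniformly bounded, because $q$ stays in a compact set and so does $o_t$ modulo $I(X)$. Now $-e_t(q)$ is the gradient of $d$ in the first variable. Hence the differential of $e_t$ is uniformly bounded on $\mathcal B'$, and the claim follows.

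Choose a finite $\frac{\delta}{2L}$-dense subset $\{q_1,\ldots,q_l\}$ of $\mathcal B$. By (\ref{angle}) there is $t \in \mathcal T$ with $|e_t(q_i) - \gamma'(-t)| < \delta/2$ for all $i$. Then $e_t(q) \in U$ for all $q \in \mathcal B$. Since $U$ is invariant under the geodesic flow, $\xi = \grad d(o_t,\cdot)$ has the required property.
\end{proof}

\section{The distribution of parallel Jacobi fields}

\begin{defin}
A nonempty open saturated set $U$ is \emph{admissible} if $\rk$ has a constant value $k$ on $U$ with $2 \leq k < n$, and the good vectors are dense in $U$.
\end{defin}

In this section and the next we fix an admissible set $U$ and write $U_p = U \cap T_pX$. The return times of a good vector $v \in U$ will always refer to a neighborhood with compact closure in $U$. Thus every continuous $I(X)$-invariant tensor field on $U$ is bounded along $\varphi_t(v)$ at the return times.

By Lemma \ref{smooth}, $P$ and $N$ are smooth subbundles of the pull-back of $TX$ to $U$. Let $v \in U_p$, $w \in P(v)$ and $Y \in T_pX$, and extend $w$ to a local section of $P$. We denote by $\partial_Yw$ its derivative in the fiber $T_pX$, and by $\nabla_Yw$ its covariant derivative along the horizontal lift of $Y$. We define
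\[
A_wY = (\partial_Yw)^N, \qquad B_wY = (\nabla_Yw)^N,
\]
where the superscript means orthogonal projection onto $N(v)$. These expressions do not depend on the extension, and $A$ and $B$ are smooth $I(X)$-invariant tensor fields on $U$. We write $A^v_w$ if the vector $v$ has to be specified. The section $w(v) = v$ shows that $A^v_v$ is the identity on $N(v)$.

Along $\gamma_v$ we extend $v$ and $w$ by parallel transport and keep their names. Then $A_w$, $B_w$ and $R_v$ become fields of endomorphisms along $\gamma_v$, and a prime denotes the covariant derivative.

\begin{lem}\label{equations}
Along $\gamma_v$ we have $B_w = -A_w'$ and, for all tangent vectors $Y$,
\begin{align}
A_w''Y + A_wR_vY &= (R(Y,v)w)^N, \label{E1}\\
R_vA_wY &= R(Y,w)v + R(v,w)Y, \label{E2}\\
R_vA_w'Y &= (\nabla_YR)(w,v)v. \label{E3}
\end{align}
\end{lem}

\begin{proof}
Let $Y$ be any Jacobi field along $\gamma_v$. It is the variation field of the geodesics $\gamma_{v(s)}$ for a curve $v(s)$ in $U$ with $v(0) = v$. Choose $w(s) \in P(v(s))$ smoothly with $w(0) = w$. Let $w(s,t) \in P(\varphi_t(v(s)))$ be its parallel extension along $\gamma_{v(s)}$, and put $\eta(t) = \frac{D}{ds}\big|_{s=0}w(s,t)$. The velocity of $s \mapsto \varphi_t(v(s))$ at $s = 0$ has horizontal part $Y(t)$ and vertical part $Y'(t)$. Hence
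\begin{equation}\label{V1}
\eta^N = A_wY' + B_wY .
\end{equation}
Commuting the two covariant derivatives gives
\begin{equation}\label{V2}
\eta' = R(v,Y)w ,
\end{equation}
and differentiating $R(w,v)v = 0$ with respect to $s$ gives
\begin{equation}\label{V3}
R_v\eta + (\nabla_YR)(w,v)v + R(w,Y')v + R(w,v)Y' = 0 .
\end{equation}
From (\ref{V1}), (\ref{V2}) and the Jacobi equation we get
\[
(A_w' + B_w)Y' + (B_w' - A_wR_v)Y = (R(v,Y)w)^N .
\]
At any given time the values of $Y$ and $Y'$ are arbitrary. This implies $B_w = -A_w'$ and (\ref{E1}). Since $R_v\eta = R_v\eta^N$, we may insert (\ref{V1}) into (\ref{V3}), and the same argument gives (\ref{E2}) and (\ref{E3}).
\end{proof}

\begin{prop}\label{autoparallel}
We have $A_{w_1}w_2 = 0$ for all $v \in U$ and $w_1,w_2 \in P(v)$. In other words, $P$ is an autoparallel distribution on the open subset $U_p$ of the Euclidean space $T_pX$.
\end{prop}

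\begin{proof}
By continuity we may assume that $v$ is good. Along $\gamma_v$ we put
\[
E = A_{w_1}w_2, \qquad F = A_{w_2}w_1, \qquad C = R(v,w_1)w_2 .
\]
Take the inner product of (\ref{E2}), for $w = w_1$, with $w_2 \in \ker R_v$. Since $Y$ is arbitrary, the symmetries of $R$ yield $R(v,w_2)w_1 = -C$. The first Bianchi identity then gives $R(w_2,w_1)v = 2C$. So (\ref{E2}) with $w = w_1$ and $Y = w_2$ reads
\begin{equation}\label{RE}
R_vE = 3C .
\end{equation}
In particular $C$ has values in $N$, and (\ref{E1}) gives $E'' = C$ and $F'' = -C$.

Let $J = E' - F'$, so that $J' = 2C$. By (\ref{E3}) and the second Bianchi identity,
\begin{align*}
R_vJ &= (\nabla_{w_2}R)(w_1,v)v - (\nabla_{w_1}R)(w_2,v)v\\
&= -(\nabla_vR)(w_2,w_1)v = -2C' = -J'' .
\end{align*}
Thus $J$ is a Jacobi field. It equals $B_{w_2}w_1 - B_{w_1}w_2$, and so it is bounded at the return times. By Lemma \ref{bounded} it is parallel. As it has values in $N$, it vanishes.

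It follows that $C = 0$ and $E'' = 0$. Being bounded at the return times, $E$ is parallel. By (\ref{RE}) it is a parallel Jacobi field with values in $N$, and hence $E = 0$.
\end{proof}

From now on we regard $A_w$ as an endomorphism of $N(v)$.

\begin{prop}\label{real}
If $v \in U$ is good and $w \in P(v)$, then all eigenvalues of $A_w$ are real.
\end{prop}

\begin{proof}
Let $Y$ and $Z$ be Jacobi fields along $\gamma_v$ with values in $N$, and let $\eta$ and $\zeta$ be associated with them as in the proof of Lemma \ref{equations}. We first show that
\[
\Omega = \langle\eta,Z\rangle - \langle\zeta,Y\rangle
\]
is an affine function of $t$. By (\ref{V2}) and the first Bianchi identity,
\begin{equation}\label{Omega}
\Omega' = \langle\eta,Z'\rangle - \langle\zeta,Y'\rangle + R(v,w,Y,Z).
\end{equation}
By (\ref{V2}), (\ref{V3}) and the Jacobi equation for $Z$,
\begin{align*}
\langle\eta,Z'\rangle' = {}& R(v,Y,w,Z') + R(w,Y',v,Z) + R(w,v,Y',Z)\\
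&+ (\nabla_YR)(w,v,v,Z),
\end{align*}
and the same formula with $Y$ and $Z$ interchanged holds for $\langle\zeta,Y'\rangle'$. When we differentiate (\ref{Omega}), all terms containing $Y'$ or $Z'$ cancel by the symmetries of $R$. What remains is
\[
\Omega'' = (\nabla_YR)(w,v,v,Z) + (\nabla_ZR)(w,v,Y,v) + (\nabla_vR)(w,v,Z,Y),
\]
which is zero by the second Bianchi identity.

We apply this to the Jacobi fields $Y_T$ and $Z_T$ with initial values $y,z \in N(v)$. At time $T$ both vanish, so (\ref{V1}) and (\ref{Omega}) give
\[
\Omega(T) = 0, \qquad \Omega'(T) = \big(\langle A_wY_T',Z_T'\rangle - \langle A_wZ_T',Y_T'\rangle\big)(T).
\]
Since $\Omega(0) = -T\Omega'(T)$, there is a constant $c$ such that
\[
\big|\langle(A_wS_T + B_w)y,z\rangle - \langle(A_wS_T + B_w)z,y\rangle\big| \leq c\,|T|\,|Y_T'(T)|\,|Z_T'(T)|
\]
for all return times $T$. Here $A_w$ and $B_w$ are evaluated at time $0$. By Lemma \ref{bounded}(i), both $A_wS^+ + B_w$ and $A_wS^- + B_w$ are symmetric on $N(v)$. Hence $A_wW$ is symmetric, where $W$ is the restriction of $S^- - S^+$ to $N(v)$. Since $v$ is nondegenerate, $W$ is positive definite. So $A_w$ is conjugate to the symmetric endomorphism $W^{-1/2}(A_wW)W^{-1/2}$.
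\end{proof}

\section{A first integral invariant under parallel transport}

For $v \in U$ we define $\tau(v) \in P(v)$ and $f(v) \in \mathbb R$ by
\[
\langle\tau(v),w\rangle = \trace A^v_w \quad \text{for all } w \in P(v), \qquad f(v) = |v|^2\,|\tau(v)|^2 .
\]
The function $f$ is smooth and $I(X)$-invariant.

\begin{prop}\label{horizontal}
The function $f$ is constant along every parallel vector field along a curve, as long as this field has values in $U$.
\end{prop}

\begin{proof}
We first consider the geodesic flow. Let $Y_1,\ldots,Y_{n-k}$ be a parallel orthonormal frame of $N$ along $\gamma_v$. By (\ref{E1}) and (\ref{E2}),
\begin{align*}
(\trace A_w)'' &= \sum_i R(Y_i,v,w,Y_i) - \trace(R_vA_w)\\
&= \sum_i \big(R(Y_i,v,w,Y_i) - R(Y_i,w,v,Y_i)\big) = 0 .
\end{align*}
If $v$ is good, this affine function is bounded at the return times and hence constant. So $\tau$ is parallel along $\gamma_v$. By continuity, $f \circ \varphi_t = f$ on all of $U$.

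Now let $H(t)$ and $J(t)$ be the horizontal and the vertical gradient of $f$ at $\varphi_t(v)$, regarded as vector fields along $\gamma_v$. Differentiating $f \circ \varphi_t = f$ shows that $\langle H,Y\rangle + \langle J,Y'\rangle$ is constant for every Jacobi field $Y$. Therefore
\[
\langle H' - R_vJ,Y\rangle + \langle H + J',Y'\rangle = 0 .
\]
It follows that $H = -J'$ and that $J$ is a Jacobi field. If $v$ is good, then $J$ is bounded at the return times, and so it is parallel by Lemma \ref{bounded}. Thus the horizontal gradient of $f$ vanishes on a dense subset of $U$, and hence everywhere on $U$.
\end{proof}

\begin{lem}\label{rational}
For $v \in U$ consider the homogeneous polynomial $h(u) = \det A^v_u$ on $P(v)$. Then $h(v) = 1$, and for all $u \in P(v)$ near $v$ we have
\[
f(u) = \frac{|u|^2\,|\grad h(u)|^2}{h(u)^2}.
\]
In particular, the radial derivative of $f$ vanishes on $U$.
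\end{lem}

\begin{proof}
Let $V \subset U_p$ be a convex open neighborhood of $v$. By Proposition \ref{autoparallel}, a line segment in $U_p$ which is tangent to $P$ at one point lies in a leaf of $P$, and the leaves are open subsets of affine subspaces. Since $v_1 \in P(v_1)$, we get $P(v_2) = P(v_1)$ whenever $v_1,v_2 \in V$ and $v_2 \in P(v_1)$.

Let $u \in P(v) \cap V$, $w \in P(v)$ and $Y \in N(v)$. Choose smooth curves $u(s),w(s) \in P(v+sY)$ through $u$ and $w$. Their velocities at $s = 0$ have $N(v)$-components $A^v_uY$ and $A^v_wY$. For small $s$ we have $P(u(s)) = P(v+sY)$, and so $w(s)$ is also a section of $P$ along $u(s)$. Using Proposition \ref{autoparallel} at $u$ we obtain
\[
A^v_w = A^u_wA^v_u .
\]
As $A^v_v$ is the identity, $h(v) = 1$ and $A^v_u$ is invertible. Therefore
\[
\langle\tau(u),w\rangle = \trace\big(A^v_w(A^v_u)^{-1}\big) = \frac{\langle\grad h(u),w\rangle}{h(u)} .
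\]
This proves the formula, whose right hand side is homogeneous of degree zero.
\end{proof}

\begin{exa}
Let $X$ be a symmetric space of noncompact type and let $v$ be a regular vector. Then $P(v)$ is a maximal abelian subspace, and $A_w$ acts on the root space of a positive root $\alpha$ as multiplication by $\alpha(w)/\alpha(v)$. So $h$ is, up to a constant factor, the product of the positive roots taken with their multiplicities, and $f$ has poles at the walls of the Weyl chamber. The next proof finds such a pole in general.
\end{exa}

\begin{prop}\label{nonconstant}
The function $f$ is not constant on any nonempty open subset of a fiber $U_p$.
\end{prop}

\begin{proof}
Assume the contrary. Using Proposition \ref{horizontal} and parallel transport along short geodesics from $p$, we see that $f$ is constant on a nonempty open subset of $U$. This subset contains a good vector $v$. Since $k \geq 2$, there is $w \in P(v)$ which is not a multiple of $v$. Since $k < n$, Proposition \ref{real} provides a real eigenvalue $\lambda$ of $A_w$. Then $u_1 = w - \lambda v$ is nonzero and $h(u_1) = 0$.

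Put $u(s) = v + s(u_1 - v)$ and $r(s) = h(u(s))$. The polynomial $r$ satisfies $r(0) = 1$ and $r(1) = 0$, so $r'/r$ has a pole at $s = 1$. By Lemma \ref{rational}, $f(u(s))$ coincides near $s = 0$ with the rational function
\[
\frac{|u(s)|^2\,|\grad h(u(s))|^2}{r(s)^2} \geq \frac{|u(s)|^2}{|u_1 - v|^2}\left(\frac{r'(s)}{r(s)}\right)^2 .
\]
This function is unbounded as $s \to 1$. So it cannot be constant near $s = 0$, which is a contradiction.
\end{proof}

Parallel transport along a long curve may leave $U$, and so the two propositions do not yet restrict the holonomy group of $X$. To deal with this we replace $f$ by its infinitesimal symmetries. For $v \in U_p$ let
\[
\mathfrak g(v) = \{K \in \mathfrak{so}(T_pX) : \partial_{Ku}f(u) = 0 \text{ for all } u \in U_p \text{ near } v\}.
\]
This is a Lie subalgebra of $\mathfrak{so}(T_pX)$.

\begin{lem}\label{algebra}
Let $v \in U_p$.
\begin{enumerate}[\upshape (i)]
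\item If $\Pi$ is the parallel transport along a curve segment starting at $p$, and the parallel field determined by $v$ stays in $U$, then $\mathfrak g(\Pi v) = \Pi\,\mathfrak g(v)\,\Pi^{-1}$.
\item $R(Y,Z) \in \mathfrak g(v)$ for all $Y,Z \in T_pX$.
\item The restriction of $f$ to $U_p$ is real analytic, and $\mathfrak g$ is locally constant on $U_p$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The parallel fields determined by vectors near $v$ also stay in $U$. By Proposition \ref{horizontal} we have $f \circ \Pi = f$ near $v$ in $T_pX$.

(ii) Horizontal lifts of vector fields annihilate $f$, and so do their brackets. The vertical part at $u$ of the bracket of the lifts of $Y$ and $Z$ is $-R(Y,Z)u$.

(iii) We apply (i) and (ii) along $\gamma_v$. This shows that $\mathfrak g(v)$ contains $\Pi_t^{-1}R(Y,\varphi_t(v))\Pi_t$ for all $t$ and $Y$. The value of this endomorphism at $v$ is $\Pi_t^{-1}R_{\varphi_t(v)}Y$. By the definition of $P(v)$ and the symmetry of the Jacobi operators, these values span $N(v)$. So there are $K_1,\ldots,K_{n-k} \in \mathfrak g(v)$ such that the vectors $K_iv$ form a basis of $N(v)$. The analytic map
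\[
\Psi : \mathbb R^{n-k} \times P(v) \to T_pX, \qquad \Psi(s,u) = \exp\Big(\sum_i s_iK_i\Big)u,
\]
is therefore a local diffeomorphism at $(0,v)$. Near this point we have $f(\Psi(s,u)) = f(u)$, which is a rational function of $u$ by Lemma \ref{rational}. Hence $f$ is analytic near $v$ in $U_p$.

Consequently each function $u \mapsto \partial_{Ku}f(u)$ is analytic on $U_p$. If it vanishes near one point, it vanishes on the connected component of that point. This proves the last statement.
\end{proof}

\section{The rigidity theorem}

We will use two classical results on a complete, simply connected Riemannian manifold. By the theorem of Ambrose and Singer \cite{AS}, the holonomy algebra at $p$ is spanned by the endomorphisms $\Pi^{-1}R(Y,Z)\Pi$, where $\Pi$ runs through the parallel transports along curves starting at $p$. By the theorem of Berger and Simons \cite{Be,Si}, if the manifold is irreducible and its holonomy group is not transitive on the unit sphere, then it is a symmetric space of rank at least two.

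\begin{thm}\label{main}
Let $X$ be a complete, simply connected Riemannian manifold without conjugate points. Assume that there is a nonempty open set $O$ of nonzero tangent vectors of rank at least two in which the nondegenerate, strongly recurrent vectors are dense. Then $X$ is a nontrivial Riemannian product or an irreducible symmetric space of noncompact type and rank at least two.
\end{thm}

\begin{proof}
Let $k \geq 2$ be the minimum of $\rk$ on $O$. By Lemma \ref{smooth} the vectors of rank $k$ in $O$ form an open set. Let $U$ be the smallest saturated set containing them. Then $U$ is open, $\rk = k$ on $U$, and the good vectors are dense in $U$.

Assume first that $k = n$. By Lemma \ref{section}, $U_p$ is a nonempty open subset of $T_pX$ for every $p \in X$. The polynomial map $v \mapsto R_v$ vanishes on $U_p$, and hence on $T_pX$. Thus $X = \mathbb R^n$, which is a product.

Now let $k < n$, so that $U$ is admissible. Fix $p \in X$ and let $\mathfrak h$ be the holonomy algebra at $p$. It is spanned by finitely many endomorphisms of the form $\Pi^{-1}R(Y,Z)\Pi$. Choose a closed ball $\mathcal B$ which contains $p$ and the corresponding curves, and let $\xi$ be given by Lemma \ref{section}.

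Let $c : [0,1] \to \mathcal B$ be a curve with $c(0) = p$, and denote by $\Pi_{a,b}$ the parallel transport along $c$ from $c(a)$ to $c(b)$. We claim that
\[
\mathfrak g_s = \Pi_{0,s}^{-1}\,\mathfrak g(\xi(c(s)))\,\Pi_{0,s}
\]
does not depend on $s$. Fix $a \in [0,1]$ and put $u_s = \Pi_{a,s}^{-1}\xi(c(s))$. For $s$ near $a$ the vector $u_s$ is close to $\xi(c(a))$, and its parallel extension from $c(a)$ to $c(s)$ stays in $U$. By Lemma \ref{algebra}(i) and (iii),
\[
\Pi_{a,s}^{-1}\,\mathfrak g(\xi(c(s)))\,\Pi_{a,s} = \mathfrak g(u_s) = \mathfrak g(\xi(c(a))) .
\]
So $\mathfrak g_s$ is locally constant, which proves the claim. Together with Lemma \ref{algebra}(ii) it shows that
\[
\mathfrak h \subset \mathfrak g(\xi(p)) .
\]

Suppose that the holonomy group were transitive on the unit sphere of $T_pX$. Then $\mathfrak h\cdot u = u^\perp$ for all $u \neq 0$. The radial derivative of $f$ vanishes by Lemma \ref{rational}, and so $f$ would be constant near $\xi(p)$ in $U_p$. This contradicts Proposition \ref{nonconstant}.

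By the theorems of de Rham and of Berger and Simons, $X$ is a product or an irreducible symmetric space of rank at least two. In the second case it is of noncompact type, since $X$ is diffeomorphic to $\mathbb R^n$.
\end{proof}

\section{Applications to manifolds of finite volume}

In this section $M$ is a complete Riemannian manifold of finite volume without conjugate points and $X$ is its universal covering space. We say that $M$ is \emph{rank rigid} if $X$ satisfies the conclusion of Theorem \ref{main}.

\begin{cor}\label{volume}
If almost every vector in some nonempty open subset of $SM$ is nondegenerate and has rank at least two, then $M$ is rank rigid.
\end{cor}

\begin{proof}
The condition $\rk \geq 2$ is closed by Lemma \ref{smooth}, so it holds on the whole open set. By Remark \ref{birkhoff}, Theorem \ref{main} applies to the cone over the lift of this set.
\end{proof}

\begin{rem}
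If there are no focal points, then $S_T \leq 0 \leq S_{-T}$ for $T > 0$, and so $S^+ \leq 0 \leq S^-$. A central Jacobi field then satisfies $J'(0) = 0$ for every choice of the origin, and hence it is parallel. So every vector is nondegenerate, and Corollary \ref{volume} contains the finite volume case of the rank rigidity theorems in \cite{Ba,BS,EH,Wa}.
\end{rem}

\begin{cor}
Assume that almost every vector in $SM$ is nondegenerate, and let $X = \mathbb R^l \times X_1 \times \cdots \times X_r$ be the de Rham decomposition. Then, for each $i$, either $X_i$ is a symmetric space of noncompact type and rank at least two, or the vectors of rank one are open and dense in $TX_i$.
\end{cor}

\begin{proof}
A subgroup of finite index in the group of deck transformations preserves each factor. By Remark \ref{birkhoff}, almost every vector $v = (v_0,\ldots,v_r)$ has $v_1,\ldots,v_r \neq 0$, is nondegenerate, and is strongly recurrent with respect to this subgroup. The subspace $P(v)$ and the endomorphisms $S^\pm$ split according to the factors. Hence $v_i$ is a good vector of $X_i$, and the good vectors are dense in $TX_i$. If the open set of vectors of rank one is not dense, Theorem \ref{main} applies to the irreducible manifold $X_i$.
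\end{proof}

\begin{cor}
Assume that $M$ has rank $k \geq 2$ and that $S^+$ and $S^-$ are continuous on $SM$. If the central Jacobi fields along one geodesic form a space of dimension $k$, then $M$ is rank rigid.
\end{cor}

\begin{proof}
By continuity, $\dim\ker(S^- - S^+) \leq k$ on a nonempty open set. This kernel contains $P(v)$, which has dimension at least $k$. So all vectors in the open set are nondegenerate, and Corollary \ref{volume} applies.
\end{proof}

If $M$ is compact and has rank $k$, the Jacobi fields $w_1 + tw_2$ with $w_1,w_2 \in P(v)$ force $2k-1$ Lyapunov exponents of the geodesic flow on $SM$ to vanish. Our last application says that rigidity holds unless further exponents vanish. The relation between exponents and Green bundles which we use is known (see \cite{Ar}); we include the short argument.

\begin{cor}
Assume that $M$ is compact and has rank $k \geq 2$. If only $2k-1$ Lyapunov exponents vanish at almost every point of some nonempty open subset of $SM$, then $M$ is rank rigid.
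\end{cor}

\begin{proof}
Almost every $v$ in the open set is strongly recurrent and has an Oseledets splitting $E^s \oplus E^0 \oplus E^u$ of the space of all Jacobi fields along $\gamma_v$. Counting also the field $t\gamma_v'(t)$, we have $\dim E^0 = 2k$. Thus $E^0$ consists exactly of the fields $w_1 + tw_2$ with $w_1,w_2 \in P(v)$. By Lemma \ref{bounded}, the fields in $E^s$ are stable and those in $E^u$ are unstable. Since $S^\pm$ are symmetric, a central field $J$ has zero Wronskian with all of them. The complement of $E^s \oplus E^u$ with respect to the Wronskian is $E^0$, and so $J(0) \in P(v)$. Hence $v$ is nondegenerate, and Corollary \ref{volume} applies.
\end{proof}

\begin{exa}
Gulliver \cite{Gu} constructed compact manifolds without conjugate points which have focal points and an Anosov geodesic flow. On such a manifold the only central Jacobi fields are the multiples of $\gamma'$ \cite{Eb}. A product of two of them therefore satisfies the hypothesis of Corollary \ref{volume}. So this hypothesis is strictly weaker than higher rank together with the absence of focal points.
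\end{exa}

\begin{rem}
Nondegeneracy was used three times: to show that the Jacobi fields $J$ in Propositions \ref{autoparallel} and \ref{horizontal} are parallel, and to invert $W$ in Proposition \ref{real}. By Theorem \ref{main}, a counterexample of finite volume to rank rigidity without conjugate points would have an open and dense set of directions in which every strongly recurrent geodesic carries a central Jacobi field that is not parallel. We have not been able to exclude this case.
\end{rem}

\end{document}
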